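\documentclass[fleqn]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SA}{SA}
\DeclareMathOperator{\slope}{sl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Undecidability in $\SL(3,\Z)$]{Undecidability in $\SL(3,\Z)$ and Ping-Pong in the Affine Plane}
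\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated subsemigroup of $\SL(2,\Z)\ltimes\Z^2$, and hence of $\SL(3,\Z)$, whose \emph{membership problem} is undecidable. The \emph{vector reachability}, \emph{scalar reachability} and \emph{freeness} problems for semigroups are undecidable in these groups as well. All four results come from a game of ping-pong for unipotent affine transformations, in which the only moves that escape the table are the steps of a register machine.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Decision Problems for Matrix Semigroups}

For a finite set $S$ of $d\times d$ integer matrices, let $S^+$ be the semigroup of all non-empty products of elements of $S$. The following four questions about $S^+$ are classical.
\begin{itemize}
\item \emph{Membership.} Given $S$ and a matrix $\gamma$, is $\gamma\in S^+$?
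\item \emph{Vector reachability.} Given $S$ and $u,v\in\Z^d$, is $v\in S^+u$?
\item \emph{Scalar reachability.} Given $S$, $u\in\Z^d$ and an integer row vector $f$, is there $\gamma\in S^+$ with $f\gamma u=0$?
\item \emph{Freeness.} Given $S$, is it \emph{free}, that is, do distinct sequences of elements of $S$ always have distinct products?
\end{itemize}

Markov \cite{Markov} proved in 1947 that membership is undecidable for $d=6$. By a theorem of Mihailova \cite{Mihailova} on the product of two free groups, it is undecidable in $\SL(4,\Z)$, even for subgroups. In $\SL(2,\Z)$, which is virtually free, all four problems are decidable: see Choffrut and Karhum\"aki \cite{CK} for membership, Potapov and Semukhin \cite{PS} for reachability, and Cassaigne and Nicolas \cite{CN} for freeness.

In dimension $3$, undecidability is known when the determinants are unrestricted. Paterson \cite{Paterson} proved it for the \emph{mortality problem}, which asks whether $0\in S^+$, and Klarner, Birget, and Satterfield \cite{KBS} proved it for freeness. These proofs encode Post's correspondence problem, by embedding a product of two free semigroups in the $3\times3$ matrices. Ko, Niskanen, and Potapov \cite{KNP} showed that $\SL(3,\Z)$ admits no such embedding. The following problem has thus remained open; see the surveys \cite{DongSurvey,Lohrey}.

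\begin{problem}\label{prob:SL3}
Is the membership problem for finitely generated subsemigroups of $\SL(3,\Z)$ decidable? What about the other three problems?
\end{problem}

\subsection{The Special Affine Group}

Progress on Problem \ref{prob:SL3} has mostly consisted of algorithms for subgroups of $\SL(3,\Z)$. Colcombet, Ouaknine, Semukhin, and Worrell \cite{COSW} solved the semigroup membership problem in the Heisenberg group, and Bodart \cite{Bodart} extended this to its rational subsets.

The next natural case is $\SA(2,\Z)=\SL(2,\Z)\ltimes\Z^2$, the group of orientation preserving affine transformations of $\Z^2$. Dong \cite{Dong} proved that one can decide whether a finitely generated subsemigroup of $\SA(2,\Z)$ contains the identity, and whether it is a group. Membership in finitely generated \emph{subgroups} of $\SA(2,\Z)$ is decidable too (see \cite{KWM} and the discussion in \cite{Dong}). Dong's work leaves the following open.

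\begin{problem}\label{prob:SA2}
Is the membership problem for finitely generated subsemigroups of $\SA(2,\Z)$ decidable?
\end{problem}

For general rational affine maps of the plane, reachability is undecidable, as Bell and Potapov \cite{BP} showed by a reduction from Post's problem. By \cite{KNP}, that route is closed in $\SA(2,\Z)$.

\subsection{Main Results}

We answer both problems in the negative.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $E\subseteq\N$ be recursively enumerable. There exist finite sets $S_1,S_2\subset\SA(2,\Z)$, a point $u_\infty\in\Z^2\setminus\{0\}$, and computable sequences of elements $\gamma_n\in\SA(2,\Z)$, of points $u_n\in\Z^2\setminus\R u_\infty$, and of finite sets $\Sigma_n\subset\SA(2,\Z)$ of constant cardinality, such that for every $n\in\N$ the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $n\in E$;
\item $\gamma_n\in S_1^+$;
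\item $u_\infty\in S_2^+u_n$;
\item $S_2^+u_n$ meets the line $\R u_\infty$;
\item $\Sigma_n$ is not free.
\end{enumerate}
\end{theorem}

Together with the results on $\SL(2,\Z)$ quoted above, this determines the dimension in which each of the four problems becomes undecidable.

\begin{corollary}[Undecidability in $\SL(3,\Z)$]\label{cor:SL3}
For every $d\geq3$, the membership, vector reachability, scalar reachability and freeness problems for finite subsets of $\SL(d,\Z)$ are undecidable. The first three are undecidable for a fixed set $S$, and the last one for sets of a fixed cardinality.
\end{corollary}

Nuccio and Rodaro \cite{NR} showed that mortality is decidable for $2\times2$ integer matrices of determinant $0$ or $\pm1$. The analogous statement in dimension $3$ is false.

\begin{corollary}[Mortality]\label{cor:mortality}
There is a finite set $S\subset\SL(3,\Z)$ for which no algorithm decides, given an integer matrix $P$ of rank one, whether $0\in(S\cup\{P\})^+$.
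\end{corollary}

The construction needs only a small part of $\SA(2,\Z)$.

\begin{corollary}[Subgroups]\label{cor:subgroups}
Let $\Gamma\leq\SA(2,\Z)$ contain a non-trivial translation. Assume that its image in $\SL(2,\Z)$ is not virtually solvable and contains a non-trivial unipotent element. Then Theorem \ref{thm:main} holds with $S_1$, $S_2$, $\gamma_n$ and $\Sigma_n$ inside $\Gamma$. In particular, the four problems are undecidable in every finite index subgroup of $\SL(3,\Z)$.
\end{corollary}

\subsection{Outline of the Article}

Our method is ping-pong for affine transformations of the plane. It was used by Breuillard, Green, Guralnick, and Tao \cite[Appendix C]{BGGT}, and made quantitative in $\SA(2,\Z)$ by Pham \cite{Pham}, to produce free groups whose action is locally commutative. There, the table consists of cones around the axes of the players. Explicit estimates show that the linear parts overcome the translation parts, so that a point which is caught in the table never comes back.

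We follow this scheme with players that are unipotent, and whose orbits lie on parabolas. For such a player $A$ and a lattice point $v$ away from its axis, the linear part wins for all positive powers $A^m$ with at most one exception. The exceptional exponent is proportional to a coordinate of $v$, and for it the translation part cancels the growth exactly. Two consecutive exceptional moves multiply a point of the diagonal by a prescribed rational number, while any other move throws it into a cone which it cannot leave. This suffices to simulate a register machine.

Two further ingredients are standard. The machines are those of Minsky \cite{Minsky}, and the device of storing the states of an automaton in free generators is used, for instance, by Lohrey and Steinberg \cite{LS}.

Section \ref{sec:prelim} fixes notation and derives Corollaries \ref{cor:SL3} and \ref{cor:mortality} from the Main Theorem. Section \ref{sec:pingpong} contains the linear and affine ping-pong lemmas, and Section \ref{sec:proof} the proof of the Main Theorem. In Section \ref{sec:subgroups}, we prove Corollary \ref{cor:subgroups} and list some remaining questions.

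\section{Notations and Preliminaries}\label{sec:prelim}

\subsection{Affine Transformations and Cones}

An element $g\in\SA(2,\Z)$ acts by $gv=\theta(g)v+\tau(g)$, with linear part $\theta(g)\in\SL(2,\Z)$ and translation part $\tau(g)\in\Z^2$. We regard $\SL(2,\Z)$ as the stabilizer of $0$, and write $t_v$ for the translation by $v$. The map
\begin{equation}\label{eq:embedding}
g\mapsto\begin{pmatrix}\theta(g)&\tau(g)\\0&1\end{pmatrix}
\end{equation}
embeds $\SA(2,\Z)$ in $\SL(3,\Z)$.

The \emph{slope} of a non-zero vector $v=(x,y)$ is $\slope(v)=y/x\in\P^1(\R)=\R\cup\{\infty\}$. For $J\subseteq\P^1(\R)$, we define the cone
\[
\cN(J)=\{v\in\Z^2\setminus\{0\}\,:\,\slope(v)\in J\}.
\]
Our cones thus consist of lattice points, and never contain $0$. We let $\|\cdot\|$ be the Euclidean norm, and we put
\[
I=(-2,-\tfrac12),\qquad \cK=\cN(I).
\]
Throughout, $k\geq100$ is a fixed integer, and
\[
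L=\begin{pmatrix}1&0\\k&1\end{pmatrix},\qquad R=\begin{pmatrix}1&k\\0&1\end{pmatrix}.
\]

\subsection{Register Machines}

A \emph{machine} consists of a finite set $Q$ of states, containing distinct states $s_0$ and $s_\infty$, and a finite set of \emph{instructions}
\[
\iota=(s,j,\kappa,s'),\qquad s,s'\in Q,\quad j\in\{1,\dots,6\},\quad \kappa\in\{\tfrac13,\tfrac12,1,2,3\}.
\]
We require that $s\neq s_\infty$ and $s'\neq s_0$, and that for each pair $(s,j)$ there is at most one instruction. A \emph{configuration} is a pair $(s,N)$, where $s\in Q$ and $N\geq1$ is an integer. The instruction $\iota$ leads from $(s,N)$ to $(s',\kappa N)$, provided that $N\equiv j\pmod 6$ and $\kappa N\in\Z$.

\begin{proposition}[Minsky]\label{prop:Minsky}
Let $E\subseteq\N$ be recursively enumerable, and let $N_n=2^{2^n}$. There is a machine which, started at $(s_0,N_n)$, reaches $(s_\infty,1)$ if $n\in E$, and never reaches the state $s_\infty$ if $n\notin E$.
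\end{proposition}

\begin{proof}
By \cite[Chapter 14]{Minsky}, there is a deterministic two-counter machine which halts on the input $(2^n,0)$ if and only if $n\in E$. Its operations are to increment a counter, and to test whether a counter is zero, decrementing it if it is not. After adding states, we may assume that it never returns to its initial state and that it empties both counters before halting.

Store the counters $(a,b)$ as $N=2^a3^b$. Incrementing and decrementing become multiplication and division by $2$ or $3$, and the outcome of a zero test depends only on $N$ modulo $6$.
\end{proof}

\subsection{Automata}

An \emph{automaton} is a finite directed graph in which each edge $e$ carries a label $g(e)\in\SA(2,\Z)$. Paths are always non-empty. The label of a path $\pi$ which traverses $e_1,\dots,e_m$ in this order is
\[
g(\pi)=g(e_m)\cdots g(e_1),
\]
and the \emph{linear part} of $\pi$ is $\theta(g(\pi))$. We call an automaton \emph{admissible} if the linear parts of its edges lie in $\langle L,R\rangle$ and no closed path has trivial linear part.

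\subsection{Proofs of Corollaries \ref{cor:SL3} and \ref{cor:mortality}}

Apply Theorem \ref{thm:main} to a set $E$ which is recursively enumerable but not recursive, and use the embedding \eqref{eq:embedding}. For $u\in\Z^2$, let $\hat u=(u,1)\in\Z^3$, so that $\gamma\hat u=\widehat{\gamma u}$ for $\gamma\in\SA(2,\Z)$. Let $f$ be the integer row vector with $f\hat u=\det(u_\infty,u)$.

Conditions (ii) to (v) are then instances of the four problems in $\SL(3,\Z)$. A block diagonal embedding gives Corollary \ref{cor:SL3} for all $d\geq3$.

For Corollary \ref{cor:mortality}, let $S=S_2$ and $P=\hat u_nf$. A product which involves $P$ has the form
\[
\delta_0P\delta_1P\cdots P\delta_r=\Big(\prod_{0<i<r}f\delta_i\hat u_n\Big)\,(\delta_0\hat u_n)(f\delta_r),\qquad \delta_i\in S_2^+\cup\{1\}.
\]
It vanishes if and only if some $f\delta_i\hat u_n$ with $0<i<r$ does. Since $f\hat u_n\neq0$, we have $0\in(S\cup\{P\})^+$ if and only if (iv) holds.\qed

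\section{Ping-Pong Lemmas}\label{sec:pingpong}

We play two games. The first is linear, and will let us pass from automata to semigroups. The second is affine, and performs the computation.

\subsection{Linear Ping-Pong}

Recall the classical ping-pong lemma (see \cite[\S II.B]{Harpe}). Let $g_1,\dots,g_r$, with $r\geq3$, be bijections of a set which has pairwise disjoint non-empty subsets $X_1,\dots,X_r$. If $g_i^mX_j\subseteq X_i$ whenever $i\neq j$ and $m\neq0$, then the $g_i$ form a basis of a free group.

Let $\cA$ be an automaton. For each vertex $p$, choose an open interval $J_p\subseteq I$ and a primitive vector $f_p\in\cN(J_p)$, the intervals being pairwise disjoint. Given an integer $M\geq1$, define $c_p\in\SL(2,\Z)$ by
\begin{equation}\label{eq:cp}
c_pv=v+M\det(f_p,v)\,f_p.
\end{equation}

\begin{lemma}[Linear Ping-Pong]\label{lem:linear}
There is $M_0$, depending only on the $J_p$ and the $f_p$, such that the following hold whenever $C\geq1$ and $M\geq M_0C$.
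\begin{enumerate}[label=(\alph*)]
\item Let $p\neq q$, and let $v\in\Z^2\setminus\{0\}$ with $\slope(v)\notin J_q$. Then $c_p^{-1}c_qv$ lies in $\cN(J_p)\subseteq\cK$ and has norm greater than $C$.
\item The elements $L$, $R$ and $c_p$ form a basis of a free group. A non-trivial element of $\langle L,R\rangle$ maps $\cK$ into the complement of $\cK$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is $\delta>0$ such that $|\det(f_p,v)|\geq\delta\|v\|$ whenever $\slope(v)\notin J_p$. For such a lattice vector $v$ and for $m\neq0$, we have
\[
c_p^mv=v+mM\det(f_p,v)f_p,
\]
and the second term has norm at least $M\delta\|v\|$. If $M_0$ is large enough, it follows that $\slope(c_p^mv)\in J_p$ and $\|c_p^mv\|\geq M\delta-1>C$. Applying this to $c_q$ and then to $c_p^{-1}$ gives (a).

The map $L^m$ adds $mk$ to the slope, and $R^m$ adds $mk$ to its inverse. So the ping-pong lemma applies to $L$, $R$ and the $c_p$, with the cones
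\[
\cN(\{|t|>2\}\cup\{\infty\}),\qquad \cN(\{|t|<\tfrac12\}),\qquad \cN(J_p).
\]
In the same way, a non-empty reduced word in $L$ and $R$ maps $\cK$ into one of the first two cones, and these are disjoint from $\cK$.
\end{proof}

Given such elements $c_p$, we associate with $\cA$ the finite set
\[
S(\cA)=\{c_q\,g(e)\,c_p^{-1}\,:\,e\text{ an edge from $p$ to $q$}\}\subset\SA(2,\Z).
\]
Any non-empty sequence of edges splits uniquely into maximal paths $\pi_1,\dots,\pi_r$. Thus $\pi_i$ goes from a vertex $p_i$ to a vertex $q_i$, and $q_i\neq p_{i+1}$. The corresponding product of elements of $S(\cA)$, taken from right to left, is
\begin{equation}\label{eq:product}
c_{q_r}\,g(\pi_r)\,c_{p_r}^{-1}\ \cdots\ c_{q_2}\,g(\pi_2)\,c_{p_2}^{-1}\ c_{q_1}\,g(\pi_1)\,c_{p_1}^{-1}.
\end{equation}

\begin{lemma}[Reading off the paths]\label{lem:reduced}
Let $\cA$ be admissible, and write the linear part of each $\pi_i$ as a reduced word in $L$ and $R$. Then the linear part of \eqref{eq:product} is a reduced word in $L$, $R$ and the $c_p$. In particular, it determines $r$, as well as the endpoints and the linear part of each $\pi_i$.
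\end{lemma}

\begin{proof}
The letters $c_{p_{i+1}}^{-1}$ and $c_{q_i}$ do not cancel, since $p_{i+1}\neq q_i$. The letters $c_{q_i}$ and $c_{p_i}^{-1}$ are adjacent only if $\pi_i$ has trivial linear part, and then $p_i\neq q_i$ by admissibility.
\end{proof}

\subsection{Affine Ping-Pong}

For $\kappa\in\{\frac13,\frac12,1,2,3\}$, our players are the following elements of $\SA(2,\Z)$:
\begin{align*}
A_\kappa(x,y)&=(x-12,\ y+kx-6k-6-6\kappa),\\
B_\kappa(x,y)&=(x+ky+6k+6+6/\kappa,\ y+12).
\end{align*}
Their linear parts are $L$ and $R$, respectively. The involution $W(x,y)=(-y,-x)$ inverts slopes, and
\begin{equation}\label{eq:symmetry}
B_\kappa=WA_{1/\kappa}W.
\end{equation}
An induction on $m$ gives
\begin{equation}\label{eq:power}
A_\kappa^m(x,y)=\big(x-12m,\ y+km(x-6m)-6m(1+\kappa)\big).
\end{equation}
The large parameter $k$ appears here only through the integer $m(x-6m)$. This leads to the main estimate.

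\begin{lemma}[Ping-Pong Players]\label{lem:players}
Let $v=(x,y)\in\Z^2$ with $x\neq0$ and $|y|\leq3|x|$. Let $m\geq1$, and write $A_\kappa^mv=(x',y')$.
\begin{enumerate}[label=(\alph*)]
\item If $x=6m$, then $(x',y')=(-x,\,y-(1+\kappa)x)$, which has slope $1+\kappa-\slope(v)$.
\item If $x\neq6m$, then $|y'|>3|x'|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from \eqref{eq:power}.

For (b), put $b=x-6m$ and $h=m|b|$. Since $m$ and $|b|$ are positive integers, both are at most $h$. Hence $x=b+6m$ and $x'=b-6m$ have absolute value at most $7h$. Moreover, $|y|\leq21h$ and $6m(1+\kappa)\leq24h$. By \eqref{eq:power},
\[
|y'|\geq kh-21h-24h>21h\geq3|x'|.\qedhere
\]
\end{proof}

The table consists of $\cK$ and of the cones
\[
\cU=\cN\big((-\tfrac12,1)\big),\qquad \cU_\kappa=\cN\big(\P^1(\R)\setminus[-2,\kappa]\big),
\]
which are disjoint from $\cK$. An integer $N\geq1$ will be represented by the points
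\[
v_N=(6N,6N),\qquad v_{N,\kappa}=(-6N,-6\kappa N).
\]
They lie on the boundary lines of $\cU$ and of $\cU_\kappa$, respectively, and outside $\cK$.

\begin{proposition}[Affine Ping-Pong]\label{prop:affine}
For all integers $m,N\geq1$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item $A_\kappa^m(\cU\cup\cK)\subseteq\cU_\kappa$ and $B_\kappa^m(\cU_\kappa\cup\cK)\subseteq\cU$.
\item $A_\kappa^mv_N=v_{N,\kappa}$ if $m=N$, and $A_\kappa^mv_N\in\cU_\kappa$ otherwise.
\item $B_\kappa^mv_{N,\kappa}=v_{\kappa N}$ if $m=\kappa N$, and $B_\kappa^mv_{N,\kappa}\in\cU$ otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
A lattice point $w=(x',y')$ with $|y'|>3|x'|$ lies in every $\cU_\kappa$, and $Ww\in\cU$. In view of \eqref{eq:symmetry}, this handles all cases in which Lemma \ref{lem:players}(b) applies. It remains to check that the hypothesis of that lemma holds, and to treat the exceptional exponent.

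A point $v\in\cU\cup\cK$ has slope $t\in(-2,1)$. The exceptional power of $A_\kappa$ sends it to a point of slope $1+\kappa-t>\kappa$, which lies in $\cU_\kappa$.

If $v\in\cU_\kappa\cup\cK$, then $Wv$ has slope $t\in(-2,1/\kappa)$. The exceptional power of $A_{1/\kappa}$ sends $Wv$ to a point of slope $1+1/\kappa-t>1$. The image of this point under $W$ has slope in $(0,1)$, so it lies in $\cU$. This proves (a).

The point $v_N$ has slope $1$. Its exceptional exponent is $m=N$, and $A_\kappa^Nv_N=(-6N,-6\kappa N)$. This proves (b).

Finally, $Wv_{N,\kappa}=(6\kappa N,6N)$ has slope $1/\kappa\leq3$. The exponent $m$ is exceptional exactly when $m=\kappa N$, and then
\[
A_{1/\kappa}^m(6\kappa N,6N)=(-6\kappa N,-6\kappa N)=Wv_{\kappa N}.
\]
This proves (c).
\end{proof}

\begin{remark}
For $k=100$ and $\kappa=2$, the passage from $v_1$ to $v_2$ reads
\[
(6,6)\ \xrightarrow{A_2}\ (-6,-12)\ \xrightarrow{B_2}\ (-597,0)\ \xrightarrow{B_2}\ (12,12).
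\]
Stopping one step early leaves the point in $\cU$. A point of $\cU$ may later come arbitrarily close to the diagonal in slope, but it never reaches it.
\end{remark}

\section{Proof of the Main Theorem}\label{sec:proof}

Fix a recursively enumerable set $E$, and a machine as in Proposition \ref{prop:Minsky}.

\subsection{Simulation of the Machine}

We define an automaton $\cA$. Its vertices are the states $s\in Q$, together with two vertices $\iota_A$ and $\iota_B$ for each instruction $\iota$. An instruction $\iota=(s,j,\kappa,s')$ contributes six edges:
\begin{itemize}
\item an edge $s\to\iota_A$ labelled $A_\kappa^j$, and a loop at $\iota_A$ labelled $A_\kappa^6$;
\item edges $\iota_A\to s'$, $\iota_A\to\iota_B$, $\iota_B\to s'$ and a loop at $\iota_B$, all labelled $B_\kappa$.
\end{itemize}
The paths from $s$ to $s'$ that make a single passage through these edges have the labels
\begin{equation}\label{eq:passage}
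B_\kappa^{m'}A_\kappa^m,\qquad m,m'\geq1,\quad m\equiv j\pmod6.
\end{equation}
The linear part of any path is a non-empty positive word in $L$ and $R$, so $\cA$ is admissible. No edge enters $s_0$, and no edge leaves $s_\infty$.

Every path splits into \emph{runs}, that is, maximal subpaths whose edges all have labels of type $A$, or all of type $B$. The label of a run is a positive power of a single player. A run of $A_\kappa$ can only be followed by a run of $B_\kappa$ with the same $\kappa$. A run of type $B$ can only be followed by another run if it ends in $Q$. A path which ends in $Q$ ends with a run of type $B$.

\begin{proposition}[Simulation]\label{prop:simulation}
Let $\pi$ be a path in $\cA$ from $p$ to $q$, and let $g=g(\pi)$.
\begin{enumerate}[label=(\alph*)]
\item If $v\in\cK$, then $gv\notin\cK\cup\{0\}$. If moreover $q\in Q$, then $gv\in\cU$.
\item If $p=s_0$, then $gv_{N_n}\notin\cK\cup\{0\}$. If moreover $q=s_\infty$ and $n\notin E$, then $gv_{N_n}\in\cU$.
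\end{enumerate}
On the other hand, if $n\in E$, then some path from $s_0$ to $s_\infty$ has a label which maps $v_{N_n}$ to $v_1$.
\end{proposition}

\begin{proof}
For (a), apply Proposition \ref{prop:affine}(a) to the successive runs. The point lies in $\cU_\kappa$ after each run of $A_\kappa$, and in $\cU$ after each run of type $B$.

For (b), follow the point $v_{N_n}$ along $\pi$. Call a run \emph{exact} if it is either $A_\kappa^N$ applied to $v_N$, or $B_\kappa^{\kappa N}$ applied to $v_{N,\kappa}$. As long as all runs are exact, the point has the form $v_N$ or $v_{N,\kappa}$ after each of them. By Proposition \ref{prop:affine}(b) and (c), the first run which is not exact sends the point into $\cU_\kappa$ or $\cU$, according to its type. From then on, the argument for (a) applies. In all cases the final point is non-zero and lies outside $\cK$.

Suppose now that $q=s_\infty$ and $gv_{N_n}\notin\cU$. Then all runs are exact. In each passage \eqref{eq:passage}, which starts at a point $v_N$, we have $N=m\equiv j\pmod6$ and $\kappa N=m'\in\Z$. So the instruction leads from $(s,N)$ to $(s',\kappa N)$, and the passage ends at $v_{\kappa N}$. Hence the machine reaches $s_\infty$ from $(s_0,N_n)$, and $n\in E$.

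Conversely, each step of the machine is realized by the passage with $m=N$ and $m'=\kappa N$. This gives the last assertion.
\end{proof}

For the freeness problem, we also need the following property.

\begin{lemma}[Unambiguity]\label{lem:unambiguous}
A path in $\cA$ is determined by its endpoints and its linear part.
\end{lemma}

\begin{proof}
Since $L$ and $R$ generate a free group, the linear part determines the type and the exponent of each run. We recover the runs in order, knowing where each one starts.

A run of type $A$ which starts at $\iota_A$ consists of loops. If a run of type $A$ with exponent $m$ starts at $s\in Q$, it uses the unique instruction $(s,j,\kappa,s')$ with $j\equiv m\pmod6$, and is again determined.

A run of type $B$ starts at $\iota_A$ or $\iota_B$ for some $\iota=(s,j,\kappa,s')$. It ends at $s'$ if another run follows, and at the given endpoint of the path otherwise. Its exponent and its endpoints determine its edges.
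\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof-main}

We compare (i) with each of the other conditions. To lighten the notation, write $N=N_n$. Let
\[
\tilde L=t_{v_1}Lt_{v_1}^{-1},\qquad \tilde R=t_{v_1}Rt_{v_1}^{-1}
\]
be the affine maps with linear parts $L$ and $R$ which fix $v_1$.

\subsubsection{Membership}

Let $\cA_1$ be obtained from $\cA$ by adding a vertex $*$, an edge $s_\infty\to*$ labelled $1$, and two loops at $*$ labelled $\tilde L^{-1}$ and $\tilde R^{-1}$. A closed path either lies in $\cA$, or consists of loops at $*$, in which case its linear part is a non-empty word in $L^{-1}$ and $R^{-1}$. So $\cA_1$ is admissible. Choose elements $c_p$ by Lemma \ref{lem:linear} with $C=1$, and put
\[
S_1=S(\cA_1),\qquad \gamma_n=c_*\,t_{v_1-v_N}\,c_{s_0}^{-1}.
\]

Assume that $n\in E$. By Proposition \ref{prop:simulation}, some path from $s_0$ to $s_\infty$ has a label $g$ with $gv_N=v_1$. Since $\theta(g)$ is a positive word in $L$ and $R$, there is a product $\delta$ of $\tilde L^{-1}$ and $\tilde R^{-1}$ with $\theta(\delta)=\theta(g)^{-1}$. Then $\delta g$ is a translation which maps $v_N$ to $v_1$, and it is the label of a path from $s_0$ to $*$. Hence $\gamma_n=c_*\,\delta g\,c_{s_0}^{-1}\in S_1^+$.

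Conversely, assume that $\gamma_n$ is a product \eqref{eq:product}. Its linear part is the reduced word $c_*c_{s_0}^{-1}$. By Lemma \ref{lem:reduced}, we have $r=1$, and $\pi_1$ goes from $s_0$ to $*$. So $t_{v_1-v_N}=\delta g$, where $g$ is the label of a path in $\cA$ from $s_0$ to $s_\infty$ and $\delta$ fixes $v_1$. It follows that $gv_N=v_1\notin\cU$, and Proposition \ref{prop:simulation}(b) gives $n\in E$. Thus (i) and (ii) are equivalent.

\subsubsection{Reachability}

With the same elements $c_p$, put
\[
S_2=S(\cA),\qquad u_n=c_{s_0}v_N,\qquad u_\infty=c_{s_\infty}v_1.
\]
A point $u$ lies on $\R u_\infty$ if and only if $c_{s_\infty}^{-1}u$ lies on the diagonal $\R v_1$. By Lemma \ref{lem:linear}(a), we have $c_{s_\infty}^{-1}u_n\in\cK$, so $u_n\notin\R u_\infty$.

The last assertion of Proposition \ref{prop:simulation} shows that (i) implies (iii), and clearly (iii) implies (iv).

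Assume that $n\notin E$, and let $\gamma\in S_2^+$ be a product \eqref{eq:product}. Then
\[
c_{s_\infty}^{-1}\gamma u_n=(c_{s_\infty}^{-1}c_{q_r})\,g(\pi_r)\,(c_{p_r}^{-1}c_{q_{r-1}})\cdots(c_{p_2}^{-1}c_{q_1})\,g(\pi_1)\,(c_{p_1}^{-1}c_{s_0})\,v_N.
\]
Only the first and the last bracket can be trivial. By Lemma \ref{lem:linear}(a), a non-trivial bracket maps every lattice point outside $\cK\cup\{0\}$ into $\cK$.

We read this expression from right to left. Either $p_1=s_0$ and $g(\pi_1)$ is applied to $v_N$, or it is applied to a point of $\cK$. By Proposition \ref{prop:simulation}, the result lies outside $\cK\cup\{0\}$. By induction, each $g(\pi_i)$ with $i\geq2$ is applied to a point of $\cK$, and again produces a point outside $\cK\cup\{0\}$.

Let $w$ be the point produced by $g(\pi_r)$. If $q_r\neq s_\infty$, the leftmost bracket maps $w$ into $\cK$. If $q_r=s_\infty$, then $w\in\cU$ by Proposition \ref{prop:simulation}. Neither $\cK$ nor $\cU$ meets the diagonal, so $\gamma u_n\notin\R u_\infty$. Thus (iv) implies (i).

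\subsubsection{Freeness}

Let $\cA_{2,n}$ be obtained from $\cA$ by adding a vertex $\circ$, an edge $s_0\to\circ$ labelled $t_{v_1-v_N}$, two loops at $\circ$ labelled $\tilde L$ and $\tilde R$, and an edge $\circ\to s_\infty$ labelled $1$. This automaton is admissible. A path which visits $\circ$ uses only the new edges, and is determined by its endpoints and its linear part. The label of any path from $s_0$ to $s_\infty$ through $\circ$ maps $v_N$ to $v_1$.

This game has two centers, $0$ and $v_1$, so we choose the table with more care. As $w$ tends to infinity in $\cU$, the slopes of $w-v_1$ can accumulate only in $[-\frac12,1]$. Hence only finitely many of these slopes lie in $[-\frac32,-\frac23]$. We choose the intervals $J_p\subset(-\frac32,-\frac23)$, independently of $n$, so as to avoid them. Since also $v_1\notin\cU$, we get
\begin{equation}\label{eq:avoid}
w\in\cU\quad\Longrightarrow\quad w-v_1\notin\cN(J_p)\cup\{0\}\quad\text{for every }p.
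\end{equation}
We now choose the $c_p$ by Lemma \ref{lem:linear} with $C=1000N$, which exceeds $100\|v_N\|$. The angle between a line of slope in $[-\frac32,-\frac23]$ and a line of slope outside $I$ is greater than $\frac1{10}$. Therefore
\begin{equation}\label{eq:absorb}
D\in\cN(J_p),\ \|D\|>C\quad\Longrightarrow\quad v_N\pm D\in\cK.
\end{equation}

Put $\Sigma_n=S(\cA_{2,n})$. This set is computable from $n$, as we may take $M$ to be a fixed multiple of $N$. Distinct edges differ in their endpoints or in their linear parts. By Lemma \ref{lem:reduced}, the set $\Sigma_n$ is thus in bijection with the set of edges, and its cardinality does not depend on $n$.

If $n\in E$, take a path in $\cA$ from $s_0$ to $s_\infty$ whose label maps $v_N$ to $v_1$. There is a path from $s_0$ to $s_\infty$ through $\circ$ with the same linear part. The two labels have the same linear part and agree at $v_N$, so they are equal. Hence $\Sigma_n$ is not free.

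Assume now that $n\notin E$, and that two distinct sequences of edges have the same product. By Lemma \ref{lem:reduced}, they split into the same number of maximal paths, $\pi_1,\dots,\pi_r$ and $\pi_1',\dots,\pi_r'$, where $\pi_i$ and $\pi_i'$ have the same endpoints $p_i,q_i$ and the same linear part. Write $g_i$ and $g_i'$ for their labels. By Lemma \ref{lem:unambiguous}, if $\pi_i\neq\pi_i'$, then both paths go from $s_0$ to $s_\infty$, one inside $\cA$ and the other through $\circ$.

Let
\[
P_i=g_i\,c_{p_i}^{-1}c_{q_{i-1}}\,g_{i-1}\cdots g_1\,c_{p_1}^{-1},
\]
and define $P_i'$ in the same way. These two elements have the same linear part, so $P_i=t_{D_i}P_i'$ for some $D_i\in\Z^2$. Put $\tilde D_1=0$, and $\tilde D_i=c_{p_i}^{-1}c_{q_{i-1}}D_{i-1}$ for $i\geq2$. Then
\begin{equation}\label{eq:recursion}
t_{D_i}=g_i\,t_{\tilde D_i}\,(g_i')^{-1}.
\end{equation}
If $\pi_i=\pi_i'$, this says that $D_i=\theta(g_i)\tilde D_i$. If $\pi_i\neq\pi_i'$, let $g$ be the label of the one that lies in $\cA$. The other label maps $v_N$ to $v_1$. Evaluating \eqref{eq:recursion} or its inverse at $v_1$, we find
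\begin{equation}\label{eq:difference}
\epsilon D_i=g(v_N+\epsilon\tilde D_i)-v_1\qquad\text{for some }\epsilon\in\{\pm1\}.
\end{equation}
Let $i_0$ be the first index with $\pi_{i_0}\neq\pi_{i_0}'$.

\begin{claim}\label{claim}
For every $i\geq i_0$, we have $D_i\notin\cN(J_{q_i})\cup\{0\}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim}]
We have $\tilde D_{i_0}=0$, and $gv_N\in\cU$ by Proposition \ref{prop:simulation}(b). So the claim for $i=i_0$ follows from \eqref{eq:difference} and \eqref{eq:avoid}.

Let $i>i_0$. By the induction hypothesis and Lemma \ref{lem:linear}(a), we have $\tilde D_i\in\cN(J_{p_i})$ and $\|\tilde D_i\|>C$. There are three cases.
\begin{itemize}
\item If $\pi_i\neq\pi_i'$, then $g(v_N+\epsilon\tilde D_i)\in\cU$ by \eqref{eq:absorb} and Proposition \ref{prop:simulation}(a). We conclude by \eqref{eq:difference} and \eqref{eq:avoid}.
\item If $\pi_i=\pi_i'$ and $\theta(g_i)\neq1$, then $D_i\notin\cK\cup\{0\}$ by Lemma \ref{lem:linear}(b).
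\item If $\pi_i=\pi_i'$ and $\theta(g_i)=1$, then $D_i\in\cN(J_{p_i})$. By admissibility $p_i\neq q_i$, so $J_{p_i}$ is disjoint from $J_{q_i}$.\qedhere
\end{itemize}
\end{proof}

In particular $D_r\neq0$, so the two products $c_{q_r}P_r$ and $c_{q_r}P_r'$ are different, a contradiction. Thus (i) and (v) are equivalent, and Theorem \ref{thm:main} is proved.\qed

\section{Subgroups of $\SA(2,\Z)$ and Related Problems}\label{sec:subgroups}

\subsection{Proof of Corollary \ref{cor:subgroups}}

The translations in $\Gamma$ form a non-trivial subgroup of $\Z^2$ which is invariant under $\theta(\Gamma)$. Since $\theta(\Gamma)$ preserves no line, this subgroup contains $d\Z^2$ for some $d\geq1$.

Every $g\in\Gamma$ has a positive power which is trivial modulo $d$. The translation part of this power lies in $d\Z^2$, so its linear part belongs to $\Gamma$. Thus every element of $\theta(\Gamma)$ has a positive power in $\Gamma\cap\SL(2,\Z)$.

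Let $F\subset\P^1(\Q)$ be the set of slopes fixed by the non-trivial unipotent elements of $\theta(\Gamma)$. It is non-empty and invariant. It is infinite, since otherwise $\theta(\Gamma)$ would be virtually solvable. Choose $\varphi\in\GL(2,\Q)$ sending three points of $F$ to $0$, $\infty$ and $-1$, and rescale it so that $\varphi(d\Z^2)\supseteq\Z^2$.

The group $\Gamma'=\varphi\Gamma\varphi^{-1}$ contains all integer translations. For each primitive vector $f$ with slope in $\varphi F$, it also contains the maps $v\mapsto v+M\det(f,v)f$ for all multiples $M$ of some positive integer. In particular, it contains $L$ and $R$ for a suitable $k\geq100$.

The set $\varphi F$ accumulates at $-1$, because it contains the orbit of $0$ under a unipotent element fixing $-1$. So we may choose all the vectors $f_p$ of Section \ref{sec:proof} with slopes in $\varphi F$, while avoiding any given finite set of slopes. Taking $M$ sufficiently divisible in \eqref{eq:cp}, we get $c_p\in\Gamma'$ for all $p$.

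All the transformations constructed in \S\ref{sec:proof-main} then lie in $\Gamma'$. We conjugate them back by $\varphi^{-1}$, and note that $\varphi^{-1}$ maps the points $u_n$ and $u_\infty$ into $\Z^2$. This proves the first assertion.

For the second, a finite index subgroup of $\SL(3,\Z)$ meets $\SA(2,\Z)$ in a finite index subgroup, and such a subgroup satisfies the hypotheses.\qed

\subsection{Remaining Questions}

The exact cancellation in Lemma \ref{lem:players} comes from the parabolic orbits of the players. We do not know whether unipotent elements can be dispensed with.

\begin{problem}
Let $\Lambda\leq\SL(2,\Z)$ be a finitely generated non-abelian free group whose non-trivial elements are all hyperbolic. Is the semigroup membership problem decidable in $\Lambda\ltimes\Z^2$?
\end{problem}

Our results also leave open two other questions about $\SL(3,\Z)$: whether one can decide if $1\in S^+$, and whether one can decide membership in finitely generated subgroups. Both are decidable in $\SA(2,\Z)$, so a proof of undecidability for either would have to leave the affine group.

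\end{document}
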